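\documentclass[12pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{microtype}
\usepackage[textwidth=410pt, centering]{geometry}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[colorlinks, citecolor=blue, linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Kcyc}{K^{\mathrm{cyc}}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\newcommand{\QQab}{\QQ^{\mathrm{ab}}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\title[An absolute height gap in cyclotomic extensions]{An absolute
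height gap in cyclotomic extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every number field $K$, the cyclotomic closure of
$K$ contains only finitely many elements of Weil height at most $1/36$
up to multiplication by roots of unity. Thus, for cyclotomic
extensions, the constant in the theorem of Amoroso and Zannier depends
on $K$ only through finitely many exceptions. The proof combines the
integrality of the minors of a circulant matrix with archimedean
estimates from Fourier analysis.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove a lower bound for the Weil height on the
cyclotomic closure of an arbitrary number field. The bound is an
absolute constant, and it holds outside finitely many cosets of the
group of roots of unity. For cyclotomic extensions whose conductor is
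coprime to the discriminant we also locate the exceptions.

Fix an algebraic closure $\overline\QQ$ of $\QQ$. We write $h$ for the
absolute logarithmic Weil height, $\mu_N$ for the group of $N$th roots
of unity and $\mu$ for the group of all roots of unity. Let $K$ be a
number field with discriminant $\Delta_K$. We set
\[
    K_N = K(\mu_N) \qquad\text{and}\qquad \Kcyc = K(\mu).
\]
The height is constant on the cosets of $\mu$ in $\overline\QQ^\times$,
so small points of $\Kcyc$ have to be counted modulo $\mu$. Our main
result is the following.

\begin{thm}\label{thm:main}
Let $K$ be a number field. The nonzero elements $\alpha \in \Kcyc$ with
$h(\alpha) \le 1/36$ lie in finitely many cosets of $\mu$.
\end{thm}

In particular, $\liminf h(\alpha_n) \ge 1/36$ for every sequence in
$(\Kcyc)^\times$ whose terms are distinct modulo $\mu$, whatever the
degree and the discriminant of $K$. Exceptions must be allowed, as $K$
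may contain $2^{1/n}$. Moreover, the statement is optimal up to the
value of the constant: for $p$ prime and $\zeta_p$ of order $p$, the
numbers $1 - \zeta_p$ are distinct modulo $\mu$ and have height at most
$\log 2$.

By the Kronecker--Weber theorem, the fields $\Kcyc$ are exactly the
finite extensions of $\QQab$. We obtain the following two consequences.

\begin{corollary}\label{cor:finite-ext}
If $L$ is a finite extension of $\QQab$, then the group $L^\times/\mu$
has only finitely many elements of height at most $1/36$.
\end{corollary}

\begin{corollary}\label{cor:northcott}
Let $K$ be a number field and let $L \subseteq \Kcyc$ be a field
containing only finitely many roots of unity. Then $L$ has only
finitely many elements of height at most $1/36$.
\end{corollary}

The second corollary holds because each coset of $\mu$ meets $L$ in a
finite set. It says that the Northcott number of $L$, in the sense of
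Vidaux and Videla~\cite{VV}, is at least $1/36$. It applies for
instance to $\Kcyc \cap \RR$ for any embedding of $\Kcyc$ in $\CC$, a
field that need not be totally real.

If we only adjoin roots of unity of order coprime to $\Delta_K$, then
all small points come from $K$.

\begin{thm}\label{thm:unramified}
Let $K$ be a number field and let $N$ be coprime to $\Delta_K$. If
$\alpha \in K_N^\times$ and $\alpha \notin \mu K^\times$, then
$h(\alpha) \ge 1/500$.
\end{thm}

For the whole cyclotomic closure, only the ramified primes contribute.

\begin{thm}\label{thm:level}
Let $K$ be a number field. There is a power $m$ of $|\Delta_K|$ such
that every nonzero $\alpha \in \Kcyc$ with $h(\alpha) < 1/500$ lies in
$\mu K_m^\times$.
\end{thm}

\subsection{Context and motivation: the dependence on the base field}

A field has the \textit{Bogomolov property} of Bombieri and
Zannier~\cite{BZ} if the height of its nonzero elements outside $\mu$
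is bounded below by a positive constant. Amoroso and
Dvornicich~\cite{AD} proved this for $\QQab$ with the constant
$(\log 5)/12$, which was later raised to $0.155097$ in~\cite{IMPW}.
Amoroso and Zannier~\cite{AZ00} proved it for the maximal abelian
extension $\Kab$ of any number field $K$. For other fields and other
heights we refer to~\cite{Hab, ADZ} and to the recent
papers~\cite{CDPT, FP}.

Let $d = [K : \QQ]$ and let $\alpha \notin \mu$ be nonzero. The
dependence of the constant on $K$ was studied in~\cite{AZ10}, where it
is shown that
\[
    h(\alpha) \ge 3^{-d^2 - 2d - 6} \qquad\text{if } \alpha \in \Kab.
\]
An element of $\Kcyc$ has degree at most $d$ over $\QQab$. So the
relative Dobrowolski bound of~\cite{AZ00} gives
\[
    h(\alpha) \ge \frac{c}{d}
    \left(\frac{\log\log 5d}{\log 2d}\right)^{13}
    \qquad\text{if } \alpha \in \Kcyc,
\]
with $c > 0$ absolute. Amoroso and Delsinne~\cite{ADe} improved the
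logarithmic factor. These bounds tend to zero with growing $d$, as they
must, and even the relative Lehmer conjecture would only give $c/d$.

This leaves open the question whether the decay is caused by finitely
many points in each field, or whether enlarging $K$ creates infinite
families of smaller and smaller height. Theorem~\ref{thm:main} answers
this question for $\Kcyc$. To our knowledge, no bound independent of
$K$ was known, even with finitely many exceptions allowed. The answer
cannot be read off from the degree over $\QQab$. Indeed, the $d$th
roots of the numbers $1 - \zeta_p$ have degree at most $d$ over
$\QQab$, have height at most $(\log 2)/d$, and represent infinitely
many cosets of $\mu$.

We do not settle the same question for $\Kab$, see
Remark~\ref{rem:abelian}, and we do not determine the best constant in
Theorem~\ref{thm:main}.

\subsection{Proof strategy}

Amoroso and Dvornicich compare an element with its image under a
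Frobenius or an inertia element at a prime $p$. The resulting
congruence yields a lower bound of size at most about $(\log p)/p$.
Over $\QQ$ one can always work with a small prime. Over $K$ all small
primes may have large residue degree, and then the argument is weak.
We show instead that a single prime dividing the conductor of $\alpha$
gives an absolute lower bound, however large this prime is.

After a descent, $\alpha$ lies in an extension $L/F$ obtained by
adjoining a $p$th root of a root of unity, and
$\alpha \notin \mu F^\times$. Multiplication by $\alpha$ is represented
by a circulant matrix of size $p$, in a basis that is orthonormal at
the archimedean places and is almost an integral basis at the finite
ones. The denominators of \emph{all} minors of this matrix are
therefore controlled by the height of $\alpha$. As the matrix is
invertible, each set of columns carries a nonzero minor. The product of
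these minors is the first factor of our auxiliary polynomial.

By the maximum principle, it is enough to estimate this polynomial when
the circulant matrix is unitary. Hadamard's inequality shows that it is
then exponentially small, unless the eigenvalues are close to the
values of a multiple of an additive character of $\FF_p$. In that case
the expressions $X_jX_{j+u+v} - X_{j+u}X_{j+v}$ in the eigenvalues are
small. Those that do not vanish at $\alpha$ form the second factor. The
product formula then gives the lower bound.

Several ingredients are borrowed. The descent and
Lemmas~\ref{lemma:denominator} and~\ref{lemma:metric} follow Amoroso
and Dvornicich~\cite{AD}. The orthogonality of cyclotomic bases is
central to the work of Cassels~\cite{Cas} and Loxton~\cite{Lox} on
cyclotomic integers of bounded house, which Dvornicich and
Zannier~\cite{DZ} extended to $\Kcyc$. Determinants and Hadamard's
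inequality were applied to Lehmer's problem by Cantor and
Straus~\cite{CS}. Our second factor is a linearity test in the spirit
of Blum, Luby and Rubinfeld~\cite{BLR}, and it is estimated by the
standard identity for the $U^2$ norm, see~\cite{Gow}.

\subsection{Outline}

Section~\ref{sec:congruences} treats the arithmetic of one step of the
cyclotomic tower and proves the nonvanishing statements. In
Section~\ref{sec:minors} we estimate circulant minors at all places. In
Section~\ref{sec:inequality} we build the auxiliary polynomial and
derive a height inequality. Theorems~\ref{thm:main},
\ref{thm:unramified} and~\ref{thm:level} are proved in
Section~\ref{sec:proofs}.

\section{Congruences}\label{sec:congruences}

Let $E$ be a number field with ring of integers $O_E$. For a place $w$
of $E$, let $|\cdot|_w$ be the absolute value extending a standard one
of $\QQ$, and put $n_w = [E_w : \QQ_w]/[E : \QQ]$. Then
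$h(x) = \sum_w n_w \log\max\{1, |x|_w\}$. For a nonzero fractional
ideal $\fa$ of $E$ and a finite place $w$, we put
$|\fa|_w = \max_{y \in \fa} |y|_w$ and
\[
    \nu(\fa) = \frac{\log N_{E/\QQ}\,\fa}{[E : \QQ]}
    = -\sum_{w \text{ finite}} n_w \log|\fa|_w.
\]
This number does not change when $\fa$ is extended to a larger field.

Throughout Sections~\ref{sec:congruences} to~\ref{sec:inequality}, we
fix a prime $p$, a root of unity $\omega$ of order $p$ and a number
field $F$.

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lemma:denominator}
Let $A$ be a finite product of finite extensions of $F$. Let $R$ be the
localization of $O_F$ at a nonzero prime $\fq$, and let $R_A$ be the
integral closure of $R$ in $A$. For each $a \in A$ there is
$b \in R_A \cap A^\times$ such that $ab \in R_A$ and
\[
    |\phi(b)|_w = \max\{1, |\phi(a)|_w\}^{-1}
\]
for every $F$-algebra homomorphism $\phi$ from $A$ to a finite
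extension $E$ of $F$ and every place $w$ of $E$ above $\fq$.
\end{lemma}
\begin{proof}
The ring $R_A$ is a product of semilocal Dedekind domains, hence of
principal ideal domains. So $a = y/b$ with $y, b \in R_A$ generating
the unit ideal and $b \in A^\times$. Then
$\max\{|\phi(y)|_w, |\phi(b)|_w\} = 1$, which is the claim.
\end{proof}

\begin{lemma}\label{lemma:metric}
Let $E/F$ be a finite Galois extension and let $\sigma \in \Gal(E/F)$.
Let $\fa$ be a nonzero fractional ideal of $E$ that contains
$\sigma(y) - y$ for all $y \in O_E$. Let $\alpha \in E$.
\begin{itemize}
    \item[(i.)] If $\sigma(\alpha) \ne \alpha$, then
    $2h(\alpha) \ge \nu(\fa) - \log 2$.
    \item[(ii.)] If $1 - \omega \in \fa$ and
    $\sigma(\alpha)^p \ne \alpha^p$, then
    $2h(\alpha) \ge \nu(\fa) - (\log 2)/p$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $M_w = \max\{1, |\alpha|_w\}\max\{1, |\sigma(\alpha)|_w\}$, so that
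$\sum_w n_w \log M_w = 2h(\alpha)$. Let $w$ be finite. Take $b$ from
Lemma~\ref{lemma:denominator}, applied to $\alpha$ and the prime of $F$
below $w$, and put $y = \alpha b$. The identity
\[
    b\,\sigma(b)\,(\sigma(\alpha) - \alpha)
    = (\sigma(y) - y)\,b - y\,(\sigma(b) - b)
\]
gives $|\sigma(\alpha) - \alpha|_w \le |\fa|_w M_w$. At an archimedean
place the left-hand side of this inequality is at most $2M_w$. The
product formula gives~(i.).

If $1 - \omega \in \fa$, then also
$|\sigma(\alpha) - \omega^k\alpha|_w \le |\fa|_w M_w$ for all $k$ and
all finite $w$. Taking the product over $k$ gives
$|\sigma(\alpha)^p - \alpha^p|_w \le |\fa|_w^p M_w^p$. The
corresponding archimedean bound is $2M_w^p$, and the product formula
gives~(ii.).
\end{proof}

For later use, set
\[
    \theta(p) = \frac{\log p}{2(p-1)} - \frac{\log 2}{2p}.
\]
We have $\theta(2) = (\log 2)/4$ and $\theta(p) \ge \log(p/2)/(2p)$.
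The function $\log(x/2)/(2x)$ first increases and then decreases for
$x \ge 3$. Evaluating it at $3$, $59$ and $1500$ gives
\begin{equation}\label{eqn:theta}
    \theta(p) > 0.028 \ \text{ if } p \le 59,
    \qquad
    \theta(p) > 0.0022 \ \text{ if } p \le 1500.
\end{equation}

We now describe one step of the cyclotomic tower. Let $\eta$ be a root
of unity with $\xi = \eta^p \in F$, and put
\[
    L = F(\eta, \omega), \qquad
    A = F[T]/(T^p - \xi), \qquad
    \Lambda = O_F[T]/(T^p - \xi).
\]
Let $O_A$ be the integral closure of $O_F$ in $A$. Let $\fc$ be the
index ideal of $\Lambda$, that is, the ideal of $O_F$ with
$\bigwedge^p \Lambda = \fc \bigwedge^p O_A$. By Cramer's rule we have
$\fc\, O_A \subseteq \Lambda$. We call
\[
    \delta = \nu(\fc)/p \ge 0
\]
the \textit{defect}. The discriminant of $\Lambda$ over $O_F$ is
$p^p O_F$. Hence $p^p O_F = \fc^2\, \fd_{A/F}$, where $\fd_{A/F}$ is
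the discriminant of $O_A$, and so
\begin{equation}\label{eqn:defect}
    2\delta = \log p - \nu(\fd_{A/F})/p.
\end{equation}

To compute defects we use the quantity
$\rho(E) = \ord_p(\Delta_E)(\log p)/[E : \QQ]$. By the tower formula
for discriminants, $\rho(E') \ge \rho(E)$ for every finite extension
$E'/E$, with equality if the extension is unramified above $p$.
By~\cite[Proposition~2.1]{Was},
\begin{equation}\label{eqn:cyc-disc}
    \rho(\QQ(\mu_{p^n})) = \left(n - \frac{1}{p-1}\right)\log p
    \qquad\text{for all } n \ge 1.
\end{equation}

For $a \in A$ and $j \in \FF_p$ we write $a_j = a(\eta\omega^j) \in L$.
The map $a \mapsto (a_j)_j$ induces an isomorphism
$A \otimes_F L \cong L^{p}$. If $Q$ is a polynomial in variables $X_j$
with $j \in \FF_p$, then $Q(a)$ denotes its value at $(a_j)_j$. Define
\[
    B_{j,u,v} = X_j X_{j+u+v} - X_{j+u}X_{j+v}
\]
and
\[
    t(a) = \frac{1}{p^3}\,
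    \#\left\{(j,u,v) \in \FF_p^3 : B_{j,u,v}(a) \ne 0\right\}.
\]
In the next two subsections we bound $\delta$ from above and $t(a)$
from below in the two situations that occur.

\subsection{Wild case}\label{sec:wild}

We say that we are in the \textit{wild case} if $\omega \in F$ and
$\eta \notin F$. Then $L/F$ is cyclic of degree $p$. Its Galois group
is generated by the automorphism $\sigma$ with
$\sigma(\eta) = \omega\eta$, and $T \mapsto \eta$ identifies $A$ with
$L$. Given $\alpha \in L^\times$, we let $a \in A^\times$ be the
corresponding element. Thus $a_j = \sigma^j(\alpha)$.

\begin{lemma}\label{lemma:wild}
In the wild case, let $\alpha \in L^\times \setminus \mu F^\times$.
Then
\[
    t(a) \ge (1 - 1/p)^2 \qquad\text{and}\qquad
    h(\alpha) \ge \theta(p) - p\delta/2.
\]
\end{lemma}
\begin{proof}
Let $u \in \FF_p^\times$ and put $\beta = \sigma^u(\alpha)/\alpha$. If
$\beta^p = 1$, then $\beta = \omega^{uk}$ for some $k$. In this case
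$\alpha\eta^{-k}$ is fixed by $\sigma^u$ and lies in $F$, contrary to
the hypothesis. So $\beta^p \ne 1$. Since $\beta$ has norm $1$ over
$F$, it follows that $\beta \notin F$. Now $B_{j,u,v}(a) = 0$ is
equivalent to $\sigma^v(\beta) = \beta$, which forces $v = 0$. This
proves the first inequality.

For $y \in O_F[\eta]$ we have $\sigma(y) - y \in (1 - \omega)O_L$. As
$\fc\,O_L \subseteq O_F[\eta]$, Lemma~\ref{lemma:metric}(ii.) applies
with $\fa = (1 - \omega)\fc^{-1}O_L$. This ideal satisfies
$\nu(\fa) = (\log p)/(p-1) - p\delta$, and the second inequality
follows.
\end{proof}

The defect vanishes in the limit along the cyclotomic tower. This is an
elementary form of a phenomenon discovered by Tate~\cite[\S3]{Tat}.

\begin{lemma}\label{lemma:wild-defect}
Let $K$ be a number field. There is a sequence $(\delta_n)_{n \ge 2}$,
depending only on $K$ and $p$ and tending to zero, with the following
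property. Suppose that $n = \ord_p N \ge 2$, that $F = K_{N/p}$ is
different from $K_N$, and that $\eta$ has order $p^n$. Then we are in
the wild case, $L = K_N$, and $\delta = \delta_n$. If
$p \nmid \Delta_K$, then $\delta_n = 0$ for all $n$.
\end{lemma}
\begin{proof}
Define $\delta_n$ by
\[
    2\delta_n = \log p - \rho(K_{p^n}) + \rho(K_{p^{n-1}}).
\]
In the situation of the statement we have $\omega \in F$ and
$K_N = F(\eta)$, so we are in the wild case. The ideal $\fd_{L/F}$
divides $p^p$, so the tower formula gives
$\nu(\fd_{L/F})/p = \rho(L) - \rho(F)$. The extensions $L/K_{p^n}$ and
$F/K_{p^{n-1}}$ are unramified above $p$. Hence~\eqref{eqn:defect}
shows that $\delta = \delta_n$.

Each $\delta_n$ is nonnegative. This is clear if
$K_{p^n} = K_{p^{n-1}}$, and otherwise it follows by taking $N = p^n$
above. By~\eqref{eqn:cyc-disc},
\[
    \sum_{k=2}^n 2\delta_k
    = (n-1)\log p - \rho(K_{p^n}) + \rho(K_p)
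    \le \rho(K_p) - \rho(\QQ(\mu_p)).
\]
So the series converges and $\delta_n \to 0$. If $p \nmid \Delta_K$,
then the right-hand side is zero.
\end{proof}

\subsection{Tame case}\label{sec:tame}

We say that we are in the \textit{tame case} if $p$ is odd, $p$ is
unramified in $F$ and $\eta = 1$. Then $L = F(\omega)$ has degree
$p - 1$ over $F$. It is totally ramified at each prime above $p$, with
uniformizer $1 - \omega$. Its Galois group consists of the
automorphisms $\sigma_j$ with $\sigma_j(\omega) = \omega^j$, for
$j \in \FF_p^\times$. We have $A = F \times L$. Given
$\alpha \in L^\times$, we put $a = (1, \alpha) \in A^\times$. Thus
$a_0 = 1$ and $a_j = \sigma_j(\alpha)$ for $j \ne 0$.

Here $\rho(F) = 0$ and $\rho(L) = \rho(\QQ(\mu_p))$. So
$\nu(\fd_{A/F}) = (p-2)\log p$ by~\eqref{eqn:cyc-disc}, and
\eqref{eqn:defect} gives
\begin{equation}\label{eqn:tame-defect}
    \delta = \frac{\log p}{p}.
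\end{equation}

The group $\FF_p^\times$ acts on the vector space
$L^\times \otimes_\ZZ \CC$. Write
$\alpha \otimes 1 = \sum_\chi \alpha_\chi$, where $\chi$ runs over the
complex characters of $\FF_p^\times$ and
$\sigma_j(\alpha_\chi) = \chi(j)\alpha_\chi$. We say that $\chi$
\textit{occurs in} $\alpha$ if $\alpha_\chi \ne 0$. Let $e(\alpha)$ be
the index in $\FF_p^\times$ of the subgroup
\[
    H = \{j \in \FF_p^\times : \sigma_j(\alpha)/\alpha \in \mu\}.
\]
This subgroup is the intersection of the kernels of the characters that
occur in $\alpha$. So $e(\alpha)$ is the least common multiple of their
orders.

\begin{lemma}\label{lemma:tame-nonvanishing}
In the tame case, suppose that a character $\chi$ of order $r \ge 2$
occurs in $\alpha \in L^\times$. Then
\[
    t(a) \ge \max\left\{1 - \frac{3}{r} - \frac{4}{p},\
    \frac14 - \frac{5}{p}\right\}
    \qquad\text{and}\qquad
    h(\alpha) \ge \theta(p).
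\]
\end{lemma}
\begin{proof}
Choose $(j,u,v) \in \FF_p^3$ uniformly at random. The four elements
\[
    j_1 = j, \qquad j_2 = j + u + v, \qquad j_3 = j + u,
    \qquad j_4 = j + v
\]
are uniformly distributed and pairwise independent. With probability at
least $1 - 4/p$ none of them is zero. Put $\chi(0) = 0$ and
\[
    Y = \chi(j_1) + \chi(j_2) - \chi(j_3) - \chi(j_4).
\]
Suppose that all $j_i$ are nonzero and that $B_{j,u,v}(a) = 0$. Taking
the $\chi$-component of the equality $a_{j_1}a_{j_2} = a_{j_3}a_{j_4}$
gives $Y\alpha_\chi = 0$, so $Y = 0$.

Two complex numbers of modulus $1$ with nonzero sum are determined by
that sum, up to order. So if all $j_i$ are nonzero and $Y = 0$, then
$\chi(j_1)$ is one of $-\chi(j_2)$, $\chi(j_3)$, $\chi(j_4)$. Each of
these three events has probability at most $1/r$. This gives
$t(a) \ge 1 - 3/r - 4/p$.

Next, $|Y|^2 \le 16$, and $|Y|^2$ has mean $4(1 - 1/p)$ by pairwise
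independence. So $Y \ne 0$ with probability at least $(1 - 1/p)/4$.
This gives $t(a) \ge 1/4 - 5/p$.

Finally, $\sigma_j(\alpha)/\alpha \notin \mu$ for some $j$. The height
bound follows from Lemma~\ref{lemma:metric}(ii.) with
$\fa = (1 - \omega)O_L$, because $\sigma_j$ lies in the inertia group
of every prime above $p$.
\end{proof}

When $e(\alpha)$ is small, ramification alone makes the height large.
The model case is that of a Gauss sum.

\begin{lemma}\label{lemma:tame-small-index}
In the tame case, let $\alpha \in L^\times \setminus \mu F^\times$ and
put $e = e(\alpha)$. Then
\[
    h(\alpha) \ge \frac{\log p}{4\pi e} - \frac{\log 2}{2}.
\]
If $e = 1$, then $h(\alpha) \ge (\log p)/(4\pi)$.
\end{lemma}
\begin{proof}
Let $g$ be a generator of $H$, of order $m = (p-1)/e$. Since the
absolute ramification indices of $L$ above $p$ equal $p - 1$, the roots
of unity of $p$-power order in $L$ form the group $\mu_p$. Those of
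order coprime to $p$ lie in $F$, since $L/F$ is totally ramified above
$p$. So $\sigma_g(\alpha) = \omega^k\epsilon\,\alpha$, where
$\epsilon \in F$ is a root of unity of order $r$ coprime to $p$. If
$g = 1$, then $\omega^k = 1$. Otherwise we multiply $\alpha$ by
$\omega^{l}$ with $l(g-1) \equiv -k \bmod p$, which changes neither its
height nor $H$. So we may assume that
$\sigma_g(\alpha) = \epsilon\,\alpha$.

Suppose that $\epsilon = 1$. Then $\alpha$ lies in the fixed field $E$
of $H$ but not in $F$. In particular $e > 1$. The extension $E/F$ has
degree $e$ and is totally ramified above $p$. Let $\fa$ be the product
of the primes of $E$ above $p$, so that $\nu(\fa) = (\log p)/e$.
Lemma~\ref{lemma:metric}(i.), applied to a generator of $\Gal(E/F)$,
gives $2h(\alpha) \ge (\log p)/e - \log 2$. This is enough.

Suppose now that $\epsilon \ne 1$. For an embedding
$\iota \colon L \to \overline\QQ_p$, define $n_\iota \in \ZZ$ by
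$|\iota(\alpha)|_p = p^{-n_\iota/(p-1)}$. At the corresponding prime,
$\alpha$ is the product of $(1 - \omega)^{n_\iota}$ and a unit. The
automorphism $\sigma_g$ acts trivially on the residue field, and
$\sigma_g(1 - \omega)/(1 - \omega)$ reduces to $g$. Hence
$\iota(\epsilon)$ reduces to $g^{n_\iota}$.

As $\iota$ varies, $\iota(\epsilon)$ takes each value of order $r$
equally often, and reduction is injective on the $r$th roots of unity.
Therefore $\exp(2\pi i\, n_\iota/m)$ takes each complex value of order
$r$ equally often. The product of $1 - \zeta$ over all $\zeta$ of order
$r$ is a nonzero integer. By the inequality between the arithmetic and
geometric means,
\[
    \frac{1}{[L : \QQ]}\sum_\iota \frac{2\pi|n_\iota|}{m}
    \ge \frac{1}{[L : \QQ]}\sum_\iota
    \left|1 - \exp(2\pi i\, n_\iota/m)\right|
    \ge 1.
\]
Since $2h(\alpha) = \sum_w n_w\bigl|\log|\alpha|_w\bigr|$, we conclude
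that
\[
    2h(\alpha)
    \ge \frac{1}{[L : \QQ]}\sum_\iota \frac{|n_\iota|\log p}{p-1}
    \ge \frac{\log p}{2\pi e}.
\]
This proves both assertions, as the case $\epsilon = 1$ does not arise
when $e = 1$.
\end{proof}

\section{Circulant minors}\label{sec:minors}

Consider the linear forms and the circulant matrix
\[
    c_k = \frac1p \sum_{j \in \FF_p} \omega^{-jk}X_j,
    \qquad
    C = (c_{k-l})_{k,l \in \FF_p}.
\]
With $W = (\omega^{jl})_{j,l}$ we have
\begin{equation}\label{eqn:diagonal}
    C = W^{-1}\operatorname{diag}(X_j)\,W.
\end{equation}
For subsets $I, J \subseteq \FF_p$ of the same size, let $D_{I,J}$ be
the minor of $C$ with rows $I$ and columns $J$. The empty minor is $1$.
By~\eqref{eqn:diagonal}, the coefficient of $X_j$ in $C$ is a matrix of
rank one. So $D_{I,J}$ has degree at most $1$ in each variable.

\subsection{Nonarchimedean places}

The coefficients of $D_{I,J}$ may have large powers of $p$ in their
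denominators. The next proposition shows that, up to the defect, these
cancel at every point coming from $A$.

\begin{prop}\label{prop:finite}
Let $a \in A$ and let $w$ be a finite place of $L$. For all $I$ and $J$
of the same size,
\[
    |D_{I,J}(a)|_w
    \le |\fc|_w^{-1}\prod_{j \in \FF_p}\max\{1, |a_j|_w\}.
\]
\end{prop}
\begin{proof}
Represent $\FF_p$ by $\{0, \dots, p-1\}$. The elements $(T/\eta)^k$
form a basis of $A \otimes_F L$, and they correspond to the columns of
$W$. By~\eqref{eqn:diagonal}, the matrix of multiplication by $a$ in
this basis is $C(a)$. Put $\Omega = 1 \wedge T \wedge \dots \wedge
T^{p-1}$. Then
\[
    \bigwedge_{l \in J} aT^l \wedge \bigwedge_{k \notin I} T^k
    = \zeta\, D_{I,J}(a)\,\Omega
\]
for some root of unity $\zeta$.

Let $\fq$ be the prime of $F$ below $w$, and take $R$, $R_A$ and $b$ as
in Lemma~\ref{lemma:denominator}. Multiplication by $b$ has determinant
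$\prod_j b_j$, so
\[
    \bigwedge_{l \in J} abT^l \wedge \bigwedge_{k \notin I} bT^k
    = \zeta\, D_{I,J}(a)\Bigl(\prod_j b_j\Bigr)\,\Omega.
\]
The left-hand side belongs to $\bigwedge^p R_A = \fc^{-1}R\,\Omega$.
The claim follows from $|b_j|_w = \max\{1, |a_j|_w\}^{-1}$.
\end{proof}

\subsection{Archimedean places}\label{sec:arch}

In this subsection $\omega$ is any complex root of unity of order $p$,
and $z = (z_j)_j \in \CC^p$ satisfies $|z_j| = 1$ for all $j$. Then
$C(z)$ is unitary by~\eqref{eqn:diagonal}, and so
$\sum_k |c_k(z)|^2 = 1$. We put
\[
    s(z) = \Bigl(\sum_{k \in \FF_p} |c_k(z)|^4\Bigr)^{1/2} \in [0,1].
\]
We use the convention $\log 0 = -\infty$.

\begin{lemma}\label{lemma:hadamard}
For each $J \subseteq \FF_p$, let $I(J) \subseteq \FF_p$ be any set of
the same size as $J$. Then
\[
    \frac{1}{p\,2^p}\sum_{J \subseteq \FF_p}\log|D_{I(J),J}(z)|
    \le \frac14\log\frac{1 + s(z)}{2}.
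\]
\end{lemma}
\begin{proof}
Put $r_k(J) = \sum_{l \in J}|c_{k-l}(z)|^2$. Write $I = I(J)$, and let
$I'$ and $J'$ be the complements of $I$ and $J$. Hadamard's inequality,
applied to the rows, gives
\[
    |D_{I,J}(z)|^2 \le \prod_{k \in I} r_k(J),
    \qquad
    |D_{I',J'}(z)|^2 \le \prod_{k \in I'} (1 - r_k(J)).
\]
By Jacobi's formula for the minors of an inverse matrix, complementary
minors of a unitary matrix have the same modulus. Hence
\[
    |D_{I,J}(z)|^4
    \le \prod_{k \in \FF_p}\max\{r_k(J), 1 - r_k(J)\}
    = \prod_{k \in \FF_p}\frac{1 + |2r_k(J) - 1|}{2}.
\]
The right-hand side does not depend on $I$. If $J$ is uniformly random,
then $2r_k(J) - 1 = \sum_l \pm|c_{k-l}(z)|^2$ with independent uniform
signs. Its mean square is $s(z)^2$, so the mean of $|2r_k(J) - 1|$ is
at most $s(z)$. We conclude by the concavity of the logarithm.
\end{proof}

This estimate gives nothing when $s(z) = 1$. The next one covers that
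range.

\begin{lemma}\label{lemma:gowers}
Let $\mathcal T \subseteq \FF_p^3$ have $tp^3$ elements, with $t > 0$.
Then
\[
    \frac{1}{p^3}\sum_{(j,u,v) \in \mathcal T}\log|B_{j,u,v}(z)|
    \le \frac t2\log\frac{2 - 2s(z)^2}{t}.
\]
\end{lemma}
\begin{proof}
Substituting $z_j = \sum_k c_k(z)\omega^{jk}$ and using the
orthogonality of characters, we find
\[
    \frac{1}{p^3}\sum_{j,u,v}
    z_j z_{j+u+v}\,\overline{z_{j+u}z_{j+v}} = s(z)^2.
\]
So the sum of $|B_{j,u,v}(z)|^2$ over $\FF_p^3$ is
$p^3(2 - 2s(z)^2)$. Its mean over $\mathcal T$ is therefore at most
$(2 - 2s(z)^2)/t$. The lemma follows by the concavity of the logarithm.
\end{proof}

\section{The height inequality}\label{sec:inequality}

For $0 < t \le 1$, define
\[
    \gamma(t) = \frac14\log\frac{8 + 2t}{8 + t}
    + \frac{t}{32}\log\frac{(4 + t)^2}{16 + 2t}.
\]
Both summands are positive and increasing in $t$. We will use the
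values
\begin{equation}\label{eqn:gamma}
    \gamma(0.96) > 0.0349, \qquad \gamma(0.24) > 0.0078.
\end{equation}

\begin{lemma}\label{lemma:calculus}
For $0 < t \le 1$ and $0 \le s \le 1$,
\[
    \frac14\log\frac{1 + s}{2} + \frac{t}{32}\log\frac{2 - 2s^2}{t}
    \le -\gamma(t).
\]
\end{lemma}
\begin{proof}
For $s < 1$, the derivative of the left-hand side with respect to $s$
is $(4 - (4 + t)s)/(16(1 - s^2))$. So the maximum is attained at
$s = 4/(4 + t)$, where the value is $-\gamma(t)$.
\end{proof}

\begin{thm}\label{thm:inequality}
Let $A$ and $\delta$ be as in Section~\ref{sec:congruences}. If
$a \in A^\times$ and $t(a) > 0$, then
\[
    \frac1p\sum_{j \in \FF_p} h(a_j)
    \ge \frac45\bigl(\gamma(t(a)) - \delta\bigr).
\]
\end{thm}
\begin{proof}
The matrix $C(a)$ is invertible, so any set of its columns is linearly
independent. For each $J \subseteq \FF_p$ we can thus choose a set
$I(J)$ of the same size with $D_{I(J),J}(a) \ne 0$. Let $\mathcal T$ be
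the set of triples with $B_{j,u,v}(a) \ne 0$. Put $n = 16p^3 2^p$ and
\[
    Q = \prod_{J \subseteq \FF_p} D_{I(J),J}^{\,16p^2}
    \prod_{(j,u,v) \in \mathcal T} B_{j,u,v}^{\,2^p}.
\]
This polynomial has coefficients in $\QQ(\omega)$, and $Q(a)$ is a
nonzero element of $L$.

Counted with multiplicity, the first product has $16p^2 2^p = n/p$
factors. Each has degree at most $1$ in a given variable $X_i$. Each of
the four indices of $B_{j,u,v}$ equals $i$ for exactly $p^2$ triples.
So the second product has degree at most $4p^2 2^p = n/(4p)$ in $X_i$.
Altogether, $Q$ has degree at most $5n/(4p)$ in each variable. For a
place $w$ of $L$, put
\[
    \ell_w = \frac1p\sum_{j \in \FF_p}\log\max\{1, |a_j|_w\}.
\]

Let $w$ be finite. We apply Proposition~\ref{prop:finite} to the first
product and the ultrametric inequality to the second, which has integer
coefficients. This gives
\begin{equation}\label{eqn:finite-bound}
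    \frac1n\log|Q(a)|_w \le -\frac1p\log|\fc|_w + \frac54\,\ell_w.
\end{equation}

Let $w$ be archimedean, given by an embedding $\tau \colon L \to \CC$.
The polynomial $\tau(Q)$ is defined by the same sets $I(J)$ and
$\mathcal T$, with $\tau(\omega)$ in place of $\omega$. Put $t = t(a)$.
If $|z_j| = 1$ for all $j$, then Lemmas~\ref{lemma:hadamard},
\ref{lemma:gowers} and~\ref{lemma:calculus} give
\[
    \frac1n\log|\tau(Q)(z)|
    \le \frac14\log\frac{1 + s(z)}{2}
    + \frac{t}{32}\log\frac{2 - 2s(z)^2}{t}
    \le -\gamma(t).
\]
By the maximum principle, a polynomial $P$ in one variable of degree at
most $k$ satisfies
$|P(x)| \le \max\{1, |x|\}^k\max_{|z| = 1}|P(z)|$. Applying this to
each variable in turn, we get
\begin{equation}\label{eqn:infinite-bound}
    \frac1n\log|Q(a)|_w \le -\gamma(t) + \frac54\,\ell_w.
\end{equation}

Multiply~\eqref{eqn:finite-bound} and~\eqref{eqn:infinite-bound} by
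$n_w$ and sum over all places. The product formula yields
\[
    0 \le -\gamma(t) + \delta + \frac{5}{4p}\sum_{j \in \FF_p}h(a_j).
    \qedhere
\]
\end{proof}

\section{Proofs}\label{sec:proofs}

The theorems of the introduction are deduced by descent from the
following bound for a single step of the cyclotomic tower.

\begin{thm}\label{thm:step}
There is an absolute constant $p_0$ with the following property. Let
$p$, $F$, $L$ and $\delta$ be as in Section~\ref{sec:congruences}, and
let $\alpha \in L^\times \setminus \mu F^\times$.
\begin{itemize}
    \item[(i.)] In the wild case, $h(\alpha) \ge 0.0279 - p\delta$.
    \item[(ii.)] In the tame case, $h(\alpha) \ge 1/500$.
    \item[(iii.)] In the tame case, $h(\alpha) > 1/36$ if $p \ge p_0$.
\end{itemize}
\end{thm}
\begin{proof}
Let $a \in A^\times$ be attached to $\alpha$ as in
Section~\ref{sec:wild} or~\ref{sec:tame}. Each $a_j$ is either $1$ or a
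conjugate of $\alpha$. So Theorem~\ref{thm:inequality} gives
\begin{equation}\label{eqn:key}
    h(\alpha) \ge \tfrac45\bigl(\gamma(t) - \delta\bigr)
    \qquad\text{whenever } 0 < t \le t(a).
\end{equation}

Consider the wild case. If $p \le 59$, then (i.) follows from
Lemma~\ref{lemma:wild} and~\eqref{eqn:theta}. If $p \ge 61$, then
$t(a) \ge (60/61)^2 > 0.96$ by the same lemma, and (i.) follows
from~\eqref{eqn:key} and~\eqref{eqn:gamma}.

Now consider the tame case, where $\delta = (\log p)/p$
by~\eqref{eqn:tame-defect}. If $e(\alpha) = 1$, then
Lemma~\ref{lemma:tame-small-index} gives
$h(\alpha) \ge (\log 3)/(4\pi) > 1/500$. Otherwise a nontrivial
character occurs in $\alpha$, and Lemma~\ref{lemma:tame-nonvanishing}
applies. For $p \le 1500$ it gives $h(\alpha) \ge \theta(p) > 1/500$.
For $p > 1500$ it gives $t(a) \ge 0.24$, while $\delta < 0.0049$. Then
\[
    h(\alpha) \ge \tfrac45(0.0078 - 0.0049) > 1/500
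\]
by~\eqref{eqn:key} and~\eqref{eqn:gamma}. This proves (ii.).

For (iii.), let $p \ge 400$. If a character of order at least $100$
occurs in $\alpha$, then $t(a) \ge 0.96$ by
Lemma~\ref{lemma:tame-nonvanishing}, and so
\[
    h(\alpha) \ge 0.0279 - \frac{\log p}{p}.
\]
Otherwise $e(\alpha)$ divides $99!$, and
Lemma~\ref{lemma:tame-small-index} gives
\[
    h(\alpha) \ge \frac{\log p}{4\pi \cdot 99!} - \frac{\log 2}{2}.
\]
Since $0.0279 > 1/36$, both lower bounds exceed $1/36$ once $p$ is
larger than an absolute constant.
\end{proof}

\begin{remark}\label{rem:abelian}
The argument needs a basis of $L$ over $F$ that is orthonormal at the
archimedean places and has small defect. A general abelian extension
need not have one. This is why our method does not reach $\Kab$ for
$K \ne \QQ$, and we do not know whether Theorem~\ref{thm:main} holds
for all the fields $\Kab$ with some absolute constant in place of
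$1/36$.
\end{remark}

\subsection{Proof of Theorems~\ref{thm:main}, \ref{thm:unramified}
and~\ref{thm:level}}

Let $\alpha \in K_N^\times$ for some $N \ge 1$. Let $M$ be the least
positive divisor of $N$ such that $\alpha \in \mu K_M^\times$. After
multiplying $\alpha$ by a root of unity, we may assume that
$\alpha \in K_M$. Let $p$ be a prime divisor of $M$, and put
$n = \ord_p M$ and $F = K_{M/p}$. By the minimality of $M$, we have
$\alpha \notin \mu F^\times$. In particular $K_M \ne F$. We use
Theorem~\ref{thm:step} in the following two cases.

\smallskip
\textsc{Case 1: $n \ge 2$.}
Let $\eta$ have order $p^n$. By Lemma~\ref{lemma:wild-defect} we are in
the wild case with $L = K_M$, and Theorem~\ref{thm:step}(i.) gives
\[
    h(\alpha) \ge 0.0279 - p\delta_n.
\]
If $p \nmid \Delta_K$, then $\delta_n = 0$, and so $h(\alpha) > 1/36$.
For each of the finitely many primes $p$ dividing $\Delta_K$, the
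sequence $(\delta_n)$ tends to zero. So there is an integer $k \ge 1$,
depending only on $K$, such that $h(\alpha) > 1/36$ whenever
$p \mid \Delta_K$ and $n > k$.

\smallskip
\textsc{Case 2: $n = 1$ and $p \nmid \Delta_K$.}
The prime $p$ is unramified in $F$, and it is odd because $K_M \ne F$.
So we are in the tame case with $L = K_M$. Theorem~\ref{thm:step} gives
$h(\alpha) \ge 1/500$, and it gives $h(\alpha) > 1/36$ if $p \ge p_0$.

\smallskip
Put $m = |\Delta_K|^k$. If $h(\alpha) < 1/500$, the two cases show that
every prime divisor $p$ of $M$ divides $\Delta_K$ and satisfies
$\ord_p M \le k$. Hence $M$ divides $m$, which proves
Theorem~\ref{thm:level}. If in addition $N$ is coprime to $\Delta_K$,
then $M = 1$. This proves Theorem~\ref{thm:unramified}.

Finally, suppose that $h(\alpha) \le 1/36$. The two cases show that $M$
divides
\[
    m' = m\prod_{p < p_0} p.
\]
So a multiple of $\alpha$ by a root of unity lies in the number field
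$K_{m'}$, which depends only on $K$. By Northcott's theorem, this field
has finitely many elements of height at most $1/36$. This proves
Theorem~\ref{thm:main}. \qed

\end{document}

% Correction needed before compiling: the statement of the lemma labelled
% lemma:hadamard must be closed by \end{lemma}, not \end{lemma}.
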